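\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cs}{\widehat{\mathbb{C}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\title{Thickness implies the corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
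We prove the corona theorem for every plane domain whose complement has dimension greater than one at all places and scales, in the sense of a lower bound for Hausdorff content. Nothing is assumed about the topology of the complement or about the connectivity of the domain. The theorem covers all domains with exterior corkscrews, the complements of all Ahlfors--David regular sets of dimension greater than one, and the complements of all square Cantor sets whose ratios stay above $1/4$, however their gaps behave. The main step is an $\eps$-approximation theorem of Varopoulos--Garnett type, in which the gradient of the approximator is integrated against the Cauchy transform of an annihilating measure.
\end{abstract}

\maketitle
\tableofcontents

\section*{List of symbols}

\begin{tabular}{cl}
$\delta$, $d(I,J)$ & distance to $E$, distance between Whitney squares (Section \ref{s:not})\\
$F$, $\mu$, $w_I$ & admissible field, $\db F$, weight of a square (Section \ref{s:not})\\
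$\Ac(\eps)$ & cost of $\eps$-approximation (Section \ref{s:not})\\
$Y$ & superharmonic majorant (Lemma \ref{l:Y})\\
$\lambda,\lambda^*,D,q$ & weights and error terms of a ball (Section \ref{s:align})\\
$O$, $\beta$, $b_I$ & far region, its density, far weight of a square (Section \ref{s:far})\\
$\Sc$, $M$ & squares that are cut, total boundary mass (Section \ref{s:cut})
\end{tabular}

\section{Introduction}

The corona problem for an open set $\Omega$ asks whether bounded holomorphic functions $f_1,\dots,f_n$ with $\inf\sum|f_j|>0$ generate $H^\infty(\Omega)$ as an ideal. Carleson \cite{C1} solved it in the disc. The extension and approximation theorems of Varopoulos \cite{V1,V2} and Garnett \cite[Chapter VIII]{G} grew out of that solution. They were carried to the complements of uniformly rectifiable sets, with no connectivity hypothesis, by Hofmann, Martell and Mayboroda \cite{HMM} and by Hofmann and Tapiola \cite{HT}. In this article we return to the problem for which these tools were made, again without connectivity hypotheses.

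The corona theorem fails on some Riemann surfaces, by an example of Cole (see \cite{Ga2}). For infinitely connected plane domains, the published positive results require special geometry. Gamelin \cite{Ga1} showed that the problem is local, and solved it when the components of the complement have diameters bounded below. Behrens \cite{B} treated certain sequences of separated discs. Carleson \cite{C2} treated complements of homogeneous subsets of a line, and Garnett and Jones \cite{GJ} removed the homogeneity. See \cite{Mo,N} for subsets of smooth curves and homogeneous subsets of Lipschitz graphs. Jones and Marshall \cite{JM} proved the theorem when the critical points of Green's function form an interpolating sequence.

A standard test case is the square Cantor set $K(\lambda_j)$. It is obtained from the unit square by replacing, at step $j$, each square with its four corner squares scaled by $\lambda_j<1/2$. Jones observed that the criterion of \cite{JM} fails when the ratios are constant (see \cite{H}). The closest earlier result we know is due to Handy \cite{H}, who proved the corona theorem for nondecreasing $\lambda_j\in(1/4,1/2)$ with $1-2\lambda_j=o(1/\log\log j)$.

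Our hypothesis concerns only the size of the complement.

\begin{defin}\label{d:thick}
A compact set $E\subset\C$ with more than one point is \emph{thick} if there are $s\in(1,2)$ and $c_0>0$ such that the Hausdorff content satisfies
\[
\mathcal H^s_\infty(E\cap B(x,r))\ge c_0r^s\qquad\text{for all }x\in E,\ 0<r\le\diam E .
\]
\end{defin}

\begin{theorem}\label{t:corona}
Let $E$ be thick and $\Omega=\Cs\setminus E$. If $f=(f_1,\dots,f_n)$ is holomorphic in $\Omega$ and $0<\eta\le|f|\le1$, then there are $g_1,\dots,g_n\in H^\infty(\Omega)$ with
\[
\sum_j f_jg_j=1,\qquad \|g_j\|_\infty\le C\eta^{-A}.
\]
The constants $C$ and $A$ depend only on $s$, $c_0$ and $n$.
\end{theorem}

The set $\Omega$ need not be connected, so the theorem also holds in each of its components.

\begin{corollary}\label{c:ex}
The corona theorem holds in the following domains:
\begin{enumerate}
\item[i)] every bounded domain $U$ with exterior corkscrews, meaning that for some $c>0$ the set $B(x,r)\setminus U$ contains a disc of radius $cr$ whenever $x\in\partial U$ and $r\le\diam U$;
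\item[ii)] every component of the complement of a compact Ahlfors--David regular set of dimension different from one;
\item[iii)] the complement of every square Cantor set $K(\lambda_j)$ with $\inf\lambda_j>1/4$.
\end{enumerate}
\end{corollary}

Part iii) removes Handy's condition on the gaps. It includes the product of two middle-thirds sets, and sets whose gaps close arbitrarily slowly. Our method does not reach the endpoint $s=1$, because it uses nonconstant H\"older continuous functions that are holomorphic off $E$. In particular it does not decide the problem for uniformly rectifiable sets.

Theorem \ref{t:corona} follows by duality from an approximation theorem. Normalize $0\in E$ and $\diam E=1$, and put $\delta(z)=\dist(z,E)$. Call a smooth map $F\colon\C\to\C^N$ \emph{admissible} if $F=O(|z|^{-2})$ at infinity and, for some $0<\rho<10^{-3}$, it vanishes on $\{\delta<\rho/2\}$ and is holomorphic on $\{\delta>2\rho\}$.

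\begin{theorem}\label{t:approx}
Let $E$ be thick, let $F$ be admissible, and let $f\in H^\infty(\Omega)$ satisfy $|f|\le1$. For every $\eps\in(0,1)$ there is $\varphi\in C^\infty(\C\setminus E)$ such that
\begin{enumerate}
\item[i)] $|\varphi-f|\le\eps$,
\item[ii)] $\int|F||\nabla\varphi|\le C\eps^{-k}\int|\db F|$.
\end{enumerate}
The constants $C$ and $k$ depend only on $s$, $c_0$ and $N$.
\end{theorem}

In the disc this follows from Garnett's $\eps$-approximation theorem and Carleson's embedding theorem. In our setting the flux of $F$ may pass through arbitrarily many generations of holes, and we let $\varphi$ depend on $F$. The proof has three parts.

First, $\db(F,fF)$ is a vector measure of controlled mass. At most places and scales its averages point in a single direction, and thickness then forces $f$ to be almost a constant $c$ wherever $|F|$ is comparatively large. Second, this says nothing about the places where $|F|$ is comparatively small, such as the far side of a wall. We show that the region where $f$ is far from $c$ can be cut into simply connected pieces at small cost, and we use the theory of the disc there with the weight $|F||f-c|^\kappa$. Third, the resulting inequality bounds the cost of approximation at one precision by the costs at a finer and a coarser precision. We close it by choosing the precision extremally.

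Several ingredients are borrowed. Powers of Cauchy integrals of Frostman measures are a device from rational approximation, used for the corona problem in \cite{H}. Lemma \ref{l:align} is an instance of quantitative differentiation, in the spirit of \cite{CKN}. The stopping time in Lemma \ref{l:disc} is Garnett's. The cuts follow Kruskal's spanning tree algorithm \cite{K}, and the algebra in the last section is H\"ormander's \cite{Ho}.

Section \ref{s:not} fixes notation, and Section \ref{s:sc} contains the estimates in simply connected domains. Section \ref{s:align} carries out the first part of the argument. We construct the far region in Section \ref{s:far} and cut it in Section \ref{s:cut}. Sections \ref{s:approx} and \ref{s:corona} complete the proofs.

\section{Notation and basic definitions}\label{s:not}

We keep the normalization $0\in E$, $\diam E=1$, and use the following conventions.
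\begin{itemize}
\item Implicit constants depend only on $s$, $c_0$ and the dimensions of the target spaces, unless a subscript shows otherwise. We put $\gamma=s-1\in(0,1)$.
\item The symbol $\int$ refers to area and $\oint$ to arc length. In an integral over the boundary of an open set, an arc is counted once for each side on which the set lies.
\item The \emph{Whitney squares} are the maximal closed dyadic squares $I$ with $\dist(I,E)\ge1000\,\ell(I)$. Thus $1000\,\ell(I)\le\delta\le2003\,\ell(I)$ on $I$. Two of them are \emph{neighbours} if they touch, and then their sides differ by a factor of at most $2$. The associated graph distance is $d(I,J)$.
\item For each dyadic $r\le1$ we fix a maximal $r/2$-separated subset of $E$. The balls $B(x,r)$ centred at these points, for all $r$, form the family $\Bc$. Those of radius $r$ cover $\{\delta\le r/2\}$.
\end{itemize}

\begin{lemma}\label{l:test}
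For $x\in E$ and $0<r\le2$ there is $g=(g_1,g_2)$, continuous on $\C$ and holomorphic in $\Omega$, such that
\[
|g(z)|\approx(1+|z-x|/r)^{-1},\qquad |g(z)-g(z')|\lesssim(|z-z'|/r)^\gamma .
\]
\end{lemma}

\begin{proof}
By thickness there are $x_1,x_2\in E\cap B(x,r)$ with $u=|x_1-x_2|/10\approx r$. Frostman's lemma gives probability measures $\nu_i$ on $E\cap \overline B(x_i,u)$ with $\nu_i(B(y,v))\lesssim(v/r)^s$ for all $y$ and $v$. Put $g_i(z)=r\int(z-\zeta)^{-1}d\nu_i(\zeta)$. The upper bound and the H\"older estimate follow by summing over dyadic annuli, since $1<s<2$. Every $z$ has $|z-x_i|\ge5u$ for one $i$. For that $i$ we have $\re\frac{z-x_i}{z-\zeta}\ge\frac56$ on the support of $\nu_i$, which gives the lower bound.
\end{proof}

Until Section \ref{s:corona} we fix $F$ and $f$ as in Theorem \ref{t:approx}. We write
\[
\mu=\db F,\qquad\|\mu\|=\int|\mu|,\qquad w_I=\frac1{\ell(I)}\int_I|F|,
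\]
and, for $\eps>0$,
\[
\Ac(\eps)=\inf\Big\{\frac1\eps\int|F||\nabla\varphi|:\ \varphi\in C^\infty(\C\setminus E),\ |\varphi-f|\le\eps\Big\}.
\]
Since $\int\mu=0$, we have $|F(z)|\lesssim\|\mu\||z|^{-2}$ for $|z|\ge5$. With $g$ as in Lemma \ref{l:test}, the function $g_i^3F$ is the Cauchy transform of $g_i^3\mu$. Hence $\int_{B(x,r)}|F|\lesssim r\int(1+|\zeta-x|/r)^{-3}|\mu|$, and summing over a net gives
\begin{equation}\label{e:crude}
\int_{\{\delta\le r\}}|F|\lesssim r\|\mu\|,\qquad r\le1 .
\end{equation}
Let $\Omega_0$ be the disc $\{|z|<10\}$ minus those closed squares of a grid of side $\rho$ that meet $\{\delta\le10\rho\}$. Every bounded component of $\C\setminus\Omega_0$ meets $E$. By \eqref{e:crude} and the mean value inequality,
\begin{equation}\label{e:outside}
\oint_{\partial\Omega_0}|F|+\int_{\C\setminus\Omega_0}\frac{|F|}{\delta}\lesssim\|\mu\| .
\end{equation}

We shall also use the following \emph{walk}. Start a Brownian motion at $z_0\notin E$, and let $z_{n+1}$ be the point where it next leaves $B(z_n,10^{-4}\delta(z_n))$. Consecutive points lie in equal or neighbouring Whitney squares.

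\begin{lemma}\label{l:walk}
There is $\alpha>0$ such that the following hold for $u\le u'\le30$ and $\delta(z_0)\le30$.
\begin{enumerate}
\item[i)] If $\delta(z_0)\le u$, the Brownian path leaves $B(z_0,u')$ before hitting $E$ with probability $\lesssim(u/u')^\alpha$.
\item[ii)] The expected number of $n$ with $u\le\delta(z_n)\le2u$ is $\lesssim1$.
\item[iii)] For a Whitney square $J$ with $\ell(J)\le1$, the expected number of $n$ with $z_n\in J$ is $\lesssim(\ell(J)/\delta(z_0))^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
By thickness, $E\cap B(x,r)$ has logarithmic capacity $\gtrsim r$ for $x\in E$ and $r\le1$. So a Brownian path that crosses an annulus of large fixed ratio centred on $E$ hits $E$ with probability bounded below. Iterating outwards gives i). From a point with $\delta\approx u$, the walk has a definite chance of reaching $\delta\ll u$ in boundedly many steps and, by i), of never returning. This gives ii). Iterating inwards around a point of $E$ nearest to $J$ bounds the probability of reaching $J$, and ii) then gives iii).
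\end{proof}

\section{Estimates in simply connected domains}\label{s:sc}

In this section $V$ is a bounded simply connected domain with piecewise smooth boundary, $\delta_V=\dist(\cdot,\partial V)$, and $\Xi$ maps the unit disc conformally onto $V$. The function $\beta\ge0$ is continuous up to the boundary, $\log\beta$ is subharmonic, and $\|\beta\|=\oint_{\partial V}\beta$. Put $G=(\beta\circ\Xi)|\Xi'|$. Then $G$ is dominated by the modulus of an outer function of $H^1$ norm comparable to $\|\beta\|$. We use three classical consequences (see \cite{G} for the background):
\begin{gather}
\int G\,d\nu\lesssim\|\nu\|_{\mathrm{Carleson}}\|\beta\|,\label{e:carleson}\\
\Big(\int_V\beta^2e^{2u}\Big)^{1/2}\lesssim\oint_{\partial V}\beta e^{u}\quad\text{for bounded harmonic }u,\label{e:carleman}\\
\int|\nabla G^{1/2}|^2(1-|w|)\lesssim\|\beta\|.\label{e:dirichlet}
\end{gather}
The first is Carleson's embedding theorem and the second is Carleman's inequality. The third follows from Green's formula, since $\Delta G\ge2|\nabla G^{1/2}|^2$.

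\begin{lemma}\label{l:Y}
There is a function $Y\ge0$ on $V$ with the following properties.
\begin{enumerate}
\item[i)] $\beta\delta_V\lesssim Y^3$, $\ |\nabla Y|\lesssim Y/\delta_V$, and $\Delta Y\le-cY/\delta_V^2$ with $c>0$ absolute.
\item[ii)] Suppose that the sets $A_j\subset\partial V$ have bounded overlap, and that $A_j$ has harmonic measure bounded below at $z_j$. Then $\sum_jY(z_j)^3\lesssim\|\beta\|$, with a constant depending on these two bounds.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_w$ be the Poisson kernel, and let $Y(\Xi(w))$ be the mean of $G^{1/3}P_w^{2/3}$ over the unit circle. If $\tau$ is an automorphism of the disc with $\tau(0)=w$, this is the mean of $((G\circ\tau)|\tau'|)^{1/3}$. It is therefore at least $(G(w)(1-|w|^2))^{1/3}$. We also have
\[
(1-|w|^2)^2\Delta_wP_w^{2/3}=-\tfrac89P_w^{2/3},\qquad(1-|w|)|\nabla_w P_w|\lesssim P_w .
\]
With Koebe's theorem this proves i).

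For ii), write $z_j=\Xi(w_j)$. The preimage of $A_j$ contains a set of measure $\gtrsim1-|w_j|$ within distance $\lesssim 1-|w_j|$ of $w_j$. The kernel $P_w^{2/3}$ has mass $\approx(1-|w|)^{1/3}$ and decays with exponent $4/3>1$. So on that set $Y(z_j)^3\lesssim(1-|w_j|)\,\mathrm M(G^{1/3})^3$, where $\mathrm M$ is the Hardy--Littlewood maximal operator. Sum over $j$ and use the boundedness of $\mathrm M$ on $L^3$.
\end{proof}

The next lemma is a form of Garnett's theorem in which the bound depends only logarithmically on the size of the function.

\begin{lemma}\label{l:disc}
Let $h$ be holomorphic in the unit disc and continuous on its closure, with $|h|\le e^L$ and $L\ge1$. There is a finite union $\Gamma$ of arcs such that $h$ has oscillation at most $1/10$ on each component of the complement of $\Gamma$, and $(1+|h|)^{-4}ds|_\Gamma$ has Carleson norm $\lesssim L$.
\end{lemma}

\begin{proof}
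Write $h^\#=|h'|/(1+|h|^2)$. Since $4(h^\#)^2=\Delta\log(1+|h|^2)$, the measure $d\nu=(h^\#)^2(1-|w|)\,dA$ has Carleson norm $\lesssim L$. Use the coordinates $w=e^{i(x+iy)}$. For a dyadic arc $Q$ let $W_Q=Q\times[|Q|/2,|Q|]$, let $W_Q^*$ be a slight enlargement, and let $m_Q=1+\min_{W_Q}|h|$. Fix a small absolute $\eta$. Call $Q$ \emph{quiet} if $y|h'|\le\eta$ on $W_Q$, and \emph{rough} otherwise.

Dufresnoy's lemma \cite[Theorem 6.1]{Ha} says that if $\int(u^\#)^2\le a\le\pi/2$ on a disc of radius $r$, then $ru^\#\lesssim\sqrt a$ at its centre. Apply it to $u=h/m_Q$, for which $u^\#\le m_Qh^\#$. We find that
\begin{equation}\label{e:rough}
\nu(W_Q^*)\gtrsim m_Q^{-4}|Q|\qquad\text{for rough }Q.
\end{equation}
For rough $Q$, put into $\Gamma$ the boundary of $W_Q$ and the level curves in $W_Q$ of $\re h$ and $\im h$ at spacing $1/20$. By the coarea formula, the levels can be chosen so that the weighted length of these curves is
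\[
\lesssim m_Q^{-4}|Q|+m_Q^{-2}(|Q|\nu(W_Q))^{1/2}\lesssim\nu(W_Q^*).
\]
Treat the central disc in the same way, at a cost $\lesssim L$.

Arrange the quiet arcs in trees, from the top down. A quiet arc $Q_0$ that is not yet in a tree starts one. Let $h_0$ be the value of $h$ at the centre of $W_{Q_0}$. The tree stops at an arc $Q$ if $Q$ is rough, or if $Q$ has \emph{drifted}, meaning that $|h-h_0|>1/100$ at the centre of $W_Q$. Let $T$ be the union of the $W_Q$ in the tree, and put $\partial T$ into $\Gamma$. The length of $\partial T$ is $\lesssim|Q_0|$, and $|h-h_0|\le1/50$ on $T$. Green's formula for $|h-h_0|^2$ and $y$ on $T$ gives
\[
\sum_{Q\text{ drifted}}|Q|\lesssim\int_T|h'|^2y+\eta|Q_0|.
\]
Indeed, the term $-|h-h_0|^2\partial_ny$ is nonnegative on the bottom edges and vanishes on the vertical ones, and all the remaining boundary terms are $O(\eta)$.

At least a third of $Q_0$ is covered by drifted arcs, or by rough stopping arcs, or by no stopping arc. In these three cases $m_{Q_0}^{-4}|Q_0|$ is bounded, respectively, by a multiple of $\nu(T)$, of the sum of $\nu(W_Q^*)$ over the rough stopping arcs, or of the measure of the unstopped set. Each of these quantities belongs to one tree only. Hence the sum of $m_{Q_0}^{-4}|Q_0|$ over the tops $Q_0\subset Q$ is $\lesssim L|Q|$, which gives the Carleson bound. The construction is finite because $h$ is uniformly continuous.
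\end{proof}

\section{Alignment and stopping squares}\label{s:align}

Put $\Phi=(F,fF)$, extended by zero to $E$, and $\Lambda(S)=\int_S\db\Phi$. The total variation of $\Lambda$ is at most $2\|\mu\|$. Angles will be measured between complex lines. For nonzero $u,u'\in\C^N$ and $|c|,|c'|\le1$,
\begin{equation}\label{e:angle}
\sin\angle\big((u,cu),(u',c'u')\big)\ge|c-c'|/2 .
\end{equation}
For a square $R$, let $\Dc_j(R)$ be its subdivision into $4^j$ equal squares.

\begin{lemma}\label{l:cauchy}
Let $R$ have side $\ell$, and let $Q\subset R$ be a square that is a union of members of $\Dc_3(R)$. Let $x\in E$ and $r\le 2$, with $\dist(B(x,r),\C\setminus Q)\ge\ell/20$. Choose $j_0\ge3$ with $2^{-j_0}\ell\approx r$. Then, for every orthogonal projection $\Pi$ and every integer $n\ge3$,
\[
\frac1r\int_{B(x,r)}|\Pi\Phi|\lesssim C_1^n\sum_{j\ge j_0}\ \sum_{\substack{S\in\Dc_j(R)\\S\subset Q}}\frac{2^{-\gamma(j-j_0)}|\Pi\Lambda(S)|}{(1+\dist(x,S)/r)^3}+\Big(\frac{C_1r}{\ell}\Big)^n\oint_{\partial Q}|\Phi| ,
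\]
where $C_1$ depends only on $s$ and $c_0$.
\end{lemma}

\begin{proof}
Take $g$ from Lemma \ref{l:test} and apply the Cauchy--Pompeiu formula to $g_i^n\Pi\Phi$ on $Q$. Since $|g|\gtrsim1$ on $B(x,r)$, the boundary integral gives the last term.

The area integral is $\pi^{-1}\int_QH\,d(\Pi\Lambda)$, where $H(\zeta)$ is the element $z\mapsto g_i(\zeta)^n/(z-\zeta)$ of $L^1(B(x,r))$. Its norm is at most $C^nr(1+|\zeta-x|/r)^{-3}$. For $|\zeta-\zeta'|\lesssim r$, the norm of $H(\zeta)-H(\zeta')$ obeys the same bound with the extra factor $(|\zeta-\zeta'|/r)^\gamma$. Let $H_j$ equal, on each square of $\Dc_j(R)$, the value of $H$ at its centre. Integrating $H=H_{j_0}+\sum_{j>j_0}(H_j-H_{j-1})$ term by term gives the double sum.
\end{proof}

Fix $K=\max(100,C_1)$. For $B=B(x,r)\in\Bc$ put
\[
B^*=B(x,4Kr),\qquad\lambda(B)=\frac1r\int_B|F|,\qquad\lambda^*(B)=\frac1r\int_{B^*}|F| .
\]
We say that $B$ is \emph{close} to a set if $B(x,Kr)$ meets it.

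\begin{lemma}\label{l:align}
There are $\theta\in(0,1/2]$ and numbers $D(B)\ge0$ with $\sum_{B\in\Bc}D(B)\lesssim\|\mu\|$ such that the following holds. Each $B=B(x,r)\in\Bc$ has a square $Q=Q_B$ of side $Kr$, with $x\in Q\subset B(x,Kr)$, and a unit vector $v$, for which, writing $\lambda^*=\lambda^*(B)$ and $D=D(B)$:
\begin{enumerate}
\item[i)] for $0<u\le1$,
\[
\frac1r\int_{B(x,Kr)\cap\{\delta\le ur\}}|F|\lesssim u^{1-\gamma}(\lambda^*+D);
\]
\item[ii)] $\oint_{\partial Q}|F|\lesssim\lambda^*$, and the sum of $r'^{-1}\int_{2B'}|F|$ over the balls $B'\in\Bc$ of radius $r'\le r$ that are close to $\partial Q$ is $\lesssim\lambda^*+D$;
\item[iii)] if $D\le\lambda^*$ and $\lambda^*>0$, and $\perp$ denotes the component orthogonal to $v$, then
\[
|\Lambda(Q)^\perp|+\frac1r\int_{2B}|\Phi^\perp|\lesssim\lambda^*\Big(\frac D{\lambda^*}\Big)^\theta,\qquad
\frac1r\int_{2B}|F|\lesssim\lambda^*\Big(\frac{|\Lambda(Q)|+D}{\lambda^*}\Big)^\theta .
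\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a square $R$ let
\[
D_j(R)=\sum_{S\in\Dc_j(R)}|\Lambda(S)|-|\Lambda(R)|\ge0,\qquad D(R)=\sum_j2^{-\gamma j}D_j(R).
\]
Let $R(y,\ell)$ be the square with centre $y$ and side $\ell$. Define $D(B)$ as the average of $D(R(y,4Kr))$ over $y\in R(x,2r)$. The function $m(\ell)=\ell^{-2}\int|\Lambda(R(y,\ell))|\,dy$ satisfies $0\le m\le2\|\mu\|$, and
\[
\ell^{-2}\int D_j(R(y,\ell))\,dy=m(2^{-j}\ell)-m(\ell).
\]
Summed over $\ell=4Kr$ with $r$ dyadic, this telescopes to at most $2j\|\mu\|$. Hence $\sum D(B)\lesssim\|\mu\|$.

Put $R=R(y,4Kr)$ and $Q=R(y,Kr)$. For three quarters of the points $y\in R(x,2r)$ we have $D(R)\lesssim D$ and $\oint_{\partial R\cup\partial Q}|F|\lesssim\lambda^*$. For such $y$, Stokes' theorem gives $|\Lambda(R)|\lesssim\lambda^*$.

For i), cover the set in question by $O(u^{-2})$ balls of radius $2ur$, centred on $E$ and with bounded overlap. Apply Lemma \ref{l:cauchy} to each of them, with $n=3$, $\Pi$ the identity and $R$ in place of $Q$. The sum of the results is
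\[
\lesssim\lambda^*+\sum_{j\ge j_0}2^{-\gamma(j-j_0)}\big(|\Lambda(R)|+D_j(R)\big)\lesssim\lambda^*+u^{-\gamma}D .
\]
Multiplying by $u$ proves i).

A ball of radius $r'=2^{-j}r$ is close to $\partial Q$ for a proportion $\lesssim2^{-j}$ of the points $y$. For all such balls $2B'\subset B^*$, and $2B'\subset B(x,Kr)$ if $j\ge4$. So by i) the sum in ii) has average $\lesssim\sum_j2^{-(1-\gamma)j}(\lambda^*+D)$. We may therefore fix $y$ so that ii) also holds.

Choose $v$ with $\Lambda(R)=|\Lambda(R)|v$. The numbers $|\Lambda(S)|-\re\langle\Lambda(S),v\rangle$, for $S\in\Dc_j(R)$, are nonnegative and have sum $D_j=D_j(R)$. Since $|a^\perp|^2\le2|a|(|a|-\re\langle a,v\rangle)$, we get for $j\ge3$
\[
\sum_{S\subset Q}|\Lambda(S)|\le|\Lambda(Q)|+D_j,\qquad\sum_{S\subset Q}|\Lambda(S)^\perp|\lesssim(\lambda^*D_j)^{1/2}+D_j .
\]
In particular $|\Lambda(Q)^\perp|\lesssim(\lambda^*D)^{1/2}$. Lemma \ref{l:cauchy} and the choice of $K$ now give
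\[
\frac1r\int_{2B}|\Phi^\perp|\lesssim C_1^n(\lambda^*D)^{1/2}+2^{-n}\lambda^*,\qquad
\frac1r\int_{2B}|F|\lesssim C_1^n(|\Lambda(Q)|+D)+2^{-n}\lambda^* .
\]
Optimizing in $n$ proves iii).
\end{proof}

\subsection{Good balls}
From now on $\sigma>0$ is a small parameter. We also use an exponent $m$, depending only on $s$ and $c_0$, which is specified in the proof of Lemma \ref{l:gaps}. In a factor $\sigma^{-C}$, the exponent $C$ always depends only on $s$, $c_0$ and $N$.

A \emph{witness} for $B=B(x,r)\in\Bc$ is a point $z\in B\cap\Omega_0$ with
\[
\delta(z)\ge\sigma^mr,\qquad\delta(z)|F(z)|\ge\sigma^m\lambda^*(B)>0 .
\]
The ball is \emph{good} if it has a witness and $D(B)\le\sigma^{(2m+4)/\theta^2}\lambda^*(B)$. There are finitely many good balls, since $F$ vanishes near $E$.

Let $B$ be good and let $z$ be a witness. The mean value inequality gives $r^{-1}\int_{2B}|F|\gtrsim\sigma^{2m}\lambda^*(B)$. Lemma \ref{l:align} iii) then gives
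\begin{equation}\label{e:good1}
|\Lambda(Q_B)|\gtrsim\sigma^{2m/\theta}\lambda^*(B),\qquad|\Lambda(Q_B)^\perp|\lesssim\sigma^4|\Lambda(Q_B)| .
\end{equation}
Since $\Phi^\perp$ is holomorphic on $B(z,\delta(z)/4)\subset2B$, it also gives $|\Phi^\perp|\lesssim\sigma^4|F(z)|$ on $\overline B(z,\delta(z)/5)$. Fix one witness $z_B$, and call $c_B=f(z_B)$ the \emph{label} of $B$. By \eqref{e:angle}, every witness $z$ satisfies
\begin{equation}\label{e:good2}
|f(z')-c_B|\le\sigma^2\qquad\text{if }|z'-z|\le\delta(z)/5\text{ and }|F(z')|\ge|F(z)| .
\end{equation}

\subsection{Stopping squares and cells}
Go through the good balls $B=B(x,r)$ in order of nonincreasing radius. \emph{Select} $B$ if both of the following hold:
\begin{itemize}
\item $B$ is not close to the boundary of any previously selected square $Q_{B'}$;
\item either $x$ lies in no previously selected square, or the smallest one that contains $x$ has a label with $|c_{B'}-c_B|>\sigma^2$.
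\end{itemize}
The selected squares are nested or disjoint, and we call their boundaries \emph{edges}. A selected square minus the smaller selected squares in it is a \emph{cell}, with the same label. The complement of all the selected squares is a cell with label $0$.

If $Q'$ is a maximal selected square strictly inside a selected square $Q$, then \eqref{e:angle} and \eqref{e:good1} show that $\Lambda(Q')$ and $\Lambda(Q)$ make an angle $\gtrsim\sigma^2$. Projecting onto the direction of $\Lambda(Q)$ gives
\[
|\Lambda(Q)|\le(1-c\sigma^4)\sum_{Q'}|\Lambda(Q')|+|\Lambda|(\text{cell of }Q).
\]
Summing over $Q$ yields $\sum|\Lambda(Q)|\lesssim\sigma^{-4}\|\mu\|$. By \eqref{e:good1} and Lemma \ref{l:align} ii),
\begin{equation}\label{e:edges}
\oint_{\text{edges}}|F|\lesssim\sum_{B\text{ selected}}\lambda^*(B)\lesssim\sigma^{-C}\|\mu\| .
\end{equation}
For $B\in\Bc$ of radius $r$, let $q(B)$ be the sum of three terms:
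\begin{itemize}
\item $D(B)$;
\item $r^{-1}\int_{2B}|F|$, if $B$ is close to the edge of a selected ball of radius at least $r$, and $0$ otherwise;
\item the sum of $\lambda^*(B')$ over the selected $B'$ with radius in $[\sigma^{m+1}r,r]$ and $Q_{B'}\cap B\ne\emptyset$.
\end{itemize}
By Lemma \ref{l:align} ii) and \eqref{e:edges},
\begin{equation}\label{e:q}
\sum_{B\in\Bc}q(B)\lesssim\sigma^{-C}\|\mu\| .
\end{equation}

\section{The far region}\label{s:far}

This section and the next two prove the following inequality.

\begin{proposition}\label{p:main}
There is $C_0$, depending only on $s$, $c_0$ and $N$, with the following property. Let $k\ge4$, $\kappa\in[k,k+1]$ and $t\ge t_0(k)$. Put $\sigma=e^{-t}$ and $L=t^{7/8}$. For $\sigma\le\eps\le1$, put $\eps_1=\eps e^{-L}$ and $\eps_2=\eps e^L$. Then
\[
\Ac(\eps)\lesssim_kL\,\eps^{-\kappa}M_0,\qquad\text{where}\quad M_0=\eps_1^\kappa\Ac(\eps_1)+\eps_2^\kappa\big(\Ac(\eps_2)+\sigma^{-C_0}\|\mu\|\big).
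\]
\end{proposition}

We take $C_0$ larger than all the exponents $C$ that occur. We take $t_0(k)$ so large that $2\sigma^2\le\eps_1\le\eps/8$ and
\begin{equation}\label{e:small}
t\,(14\eps_2/\eps_1)^\kappa\le\sigma^{-1/2}.
\end{equation}

For $i=1,2$ choose a smooth $\varphi_i$ with $|\varphi_i-f|\le\eps_i$ and $\eps_i^{-1}\int|F||\nabla\varphi_i|\le\Ac(\eps_i)+\|\mu\|$. For each cell, with label $c$, choose a level $a\in(2\eps_1,3\eps_1)$, and take the points of the closed cell in $\overline{\Omega}_0$ where $|\varphi_1-c|\le a$. The union of these sets is the \emph{near set}. Within each cell it contains $\{|f-c|\le\eps_1\}\cap\Omega_0$ and is contained in $\{|f-c|\le4\eps_1\}$. Let $\Gamma_2$ be the preimage in $\overline\Omega_0$, under $\varphi_2$, of the lines of a square grid of side $\eps_2$.

By the coarea formula and Sard's theorem, we may choose the levels and the grid so that all these curves are smooth and in general position, and so that
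\begin{equation}\label{e:curves}
\sum_{\text{cells}}\oint_{\{|\varphi_1-c|=a\}}|F|\lesssim\Ac(\eps_1)+\|\mu\|,\qquad\oint_{\Gamma_2}|F|\lesssim\Ac(\eps_2)+\|\mu\| .
\end{equation}

Consider the union of the near set, $\Gamma_2$, the edges and $\C\setminus\Omega_0$. Call a component $H$ of this union \emph{large} if $\diam H>\dist(H,E)/10$. Components that contain an edge or meet $\C\setminus\Omega_0$ are large. The \emph{far region} $O\subset\Omega_0$ is the complement of the large components.

Let $V$ be a component of $O$. It lies in one cell, with label $c$ say. The small components in $V$ enclose no large ones. Removing them from $V$, together with what they enclose, leaves a connected set that misses $\Gamma_2$. By the maximum principle, $\diam f(V)\le4\eps_2$. Define on $V$
\[
\psi=\begin{cases}\max(|f-c|,\eps_1)^\kappa&\text{if }\dist(c,f(V))\le10\eps_2,\\ \eps_2^\kappa&\text{otherwise,}\end{cases}\qquad\beta=|F|\psi .
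\]
Then $\log\beta$ is subharmonic in $O$, and $\eps_1^\kappa\le\psi\le(14\eps_2)^\kappa$. On the part of $\partial V$ that lies on the level curve $|\varphi_1-c|=a$ of its own cell, $\psi\le(4\eps_1)^\kappa$. So \eqref{e:outside}, \eqref{e:edges} and \eqref{e:curves} give
\begin{equation}\label{e:P}
P:=\oint_{\partial O}\beta\lesssim_kM_0 .
\end{equation}
For a large component $H$ put $p(H)=\oint_{\partial H}|F|+\int_H|\mu|$. The same estimates give
\begin{equation}\label{e:p}
\sum_Hp(H)\lesssim\eps_1^{-\kappa}M_0 .
\end{equation}
The function $F1_H$ is the Cauchy transform of a measure of mass $\lesssim p(H)$. Hence
\begin{equation}\label{e:pH}
\frac1{\ell(I)}\int_{I\cap H}|F|\lesssim p(H)\qquad\text{for every Whitney square }I.
\end{equation}

A Whitney square $I$ is \emph{marked} if $5I$ meets $\partial O$, and \emph{free} if $5I\subset O$. All other squares lie in $\C\setminus O$. Put
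\[
b_I=\frac1{\ell(I)}\int_{I\cap O}\beta,\qquad b_I^*=\sum_{d(I,J)\le1}b_J,\qquad\widetilde b_I=\sum_{J\cap100I\ne\emptyset}b_J .
\]

\begin{lemma}\label{l:prop}
Let $\eta>0$. If $I$ is marked, then $b_I\le C_\eta\oint_{\partial O\cap100I}\beta+\eta\widetilde b_I$. If $I$ is free and $J$ is a neighbour of $I$, then $b_I\le C_\eta b_J+\eta\widetilde b_I$.
\end{lemma}

\begin{proof}
The second claim follows from the two-constants theorem for $\log\beta$ in $5I$, applied with a small disc in $J$, together with the mean value inequality and Young's inequality.

For the first, choose a disc $U$ concentric with $I$, of radius between $20\ell(I)$ and $40\ell(I)$, with $\oint_{O\cap\partial U}\beta\lesssim\widetilde b_I$. Every large component that meets $U$ also leaves it. Hence the components $V'$ of $O\cap U$ are simply connected. One large component meets $5I$, so by Beurling's estimate $\partial O$ has harmonic measure bounded below in $V'$ at each point of $V'\cap I$.

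Let $u$ be harmonic in $V'$, equal to $\log\eta$ on $\partial U$ and to a constant $a_\eta$ on the rest of the boundary. For $a_\eta$ large, $u\ge0$ on $V'\cap I$. By \eqref{e:carleman} and the Cauchy--Schwarz inequality,
\[
\frac1{\ell(I)}\int_{V'\cap I}\beta\lesssim e^{a_\eta}\oint_{\partial V'\cap U}\beta+\eta\oint_{\partial V'\cap\partial U}\beta .
\]
Sum over $V'$ and rename $\eta$.
\end{proof}

The next lemma says that $F$ is comparatively small in the far region, up to a summable error.

\begin{lemma}\label{l:free}
Let $B=B(x,r)\in\Bc$, and let $z\in B$ lie in a free square and satisfy $\delta(z)\ge\sigma^mr$. Then
\[
\delta(z)|F(z)|\lesssim\sigma^m\lambda^*(B)+\sigma^{-C}q(B).
\]
\end{lemma}

\begin{proof}
We may assume that $z$ is a witness. By the mean value inequality,
\[
\delta(z)|F(z)|\lesssim\sigma^{-m}r^{-1}\int_{2B}|F|\le\sigma^{-m}\lambda^*(B).
\]
This settles the claim if $B$ is not good, or if $B$ is close to the edge of a selected ball of radius at least $r$. The second case includes the one where $B$ is itself selected.

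Next suppose that $z\in Q_{B'}$ for a selected ball of radius $r'<r$. Then $r'\gtrsim\delta(z)$, and $B(z,\delta(z)/4)\subset B'^*$. Thus $\delta(z)|F(z)|\lesssim\sigma^{-m}\lambda^*(B')\le\sigma^{-m}q(B)$.

In the remaining case, the selection rule shows that the cell containing $z$ has a label $c$ with $|c-c_B|\le\sigma^2$. By the maximum principle, a continuum on which $|F|\ge|F(z)|$ joins $z$ to the circle $\partial B(z,\delta(z)/5)$ inside that disc. On it $|f-c|\le2\sigma^2\le\eps_1$, by \eqref{e:good2}. So $z$ is joined within the near set to that circle, to an edge or to $\partial\Omega_0$. Thus $z$ lies in a large component, which contradicts $z\in O$.
\end{proof}

\section{Cutting the far region}\label{s:cut}

\subsection{Gaps}
Let $Z$ be the union of $\C\setminus O$ and the marked squares. Its finitely many components are the \emph{initial classes}. The \emph{budget} $p(\Cc)$ of an initial class $\Cc$ is the sum of $p(H)$ over the large components $H\subset\Cc$.

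We merge the classes one pair at a time. At each step choose points $x$ and $x'$ in different classes with $r=|x-x'|$ minimal, and call $e=(x,x')$ a \emph{gap}. Name the points so that the class $\Cc_e$ of $x$ has the smaller budget. Replace the two classes by their union, which inherits the larger budget. Stop when one class remains. We record four properties.

\begin{enumerate}
\item[(G1)] Each initial budget is discarded at most once. So $\sum_ep(\Cc_e)\lesssim\eps_1^{-\kappa}M_0$, by \eqref{e:p}.
\item[(G2)] When $e$ is chosen, points of $Z$ at distance less than $r$ from each other lie in the same class. In particular, the open disc with diameter $[x,x']$ misses $Z$. The points $x$ and $x'$ lie in disjoint marked squares, so $\delta(x)+\delta(x')\lesssim r$.
\item[(G3)] The lengths $r$ do not decrease. Once $r\ge u$, a ball of radius $Au$ meets $O(A^2)$ classes. So it contains $O(A^2)$ gaps with $u\le r\le2u$.
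\item[(G4)] If a square $I$ is not free and lies in the class $\Cc$, then $w_I\lesssim\eps_1^{-\kappa}b_I+p(\Cc)$. This follows from \eqref{e:pH}, since all the large components that meet $I$ lie in one initial class.
\end{enumerate}

Fix a small constant $\eta_0$, depending only on $K$, $s$ and $c_0$. For each gap we build a chain of neighbouring squares between the two classes, one half for each endpoint. We describe the half for $x$.

If $\delta(x)\ge\eta_0r/10$, take the squares that meet the segment from the midpoint of $[x,x']$ to $x$. Otherwise put $y=x+\eta_0(x'-x)$, so that $\delta(y)\approx\eta_0r$, and take the squares that meet the segment from the midpoint to $y$. In both cases these are boundedly many. In the second case we add a \emph{descent}. This is a chain of free squares that starts at a square containing $y$, ends next to a marked square of the class of $x$, and minimizes $\sum b_I^*$ among all such chains. The proof of Lemma \ref{l:descent} shows that such chains exist.

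If the half for the endpoint $x\in\Cc_e$ has a descent, we call the gap \emph{deep}, and denote by $I_e$ a free square containing its point $y$.

Let $\Sc$ consist of the marked squares and of the squares of all these chains. For $I\in\Sc$ choose $a_I\in(1.1,1.2)$ so that the curve $\partial(a_II)$ is in general position and $\oint_{O\cap\partial(a_II)}\beta\lesssim b_I^*$. Let $O'$ be $O$ minus these curves, and put
\[
M=P+\sum_{I\in\Sc}b_I^* .
\]
The curves of neighbouring squares cross, and a large component that meets $I$ crosses $\partial(a_II)$. So the complement of $O'$ is connected. Thus every component of $O'$ is simply connected, and $\oint_{\partial O'}\beta\lesssim M$. Our aim is to prove that $M\lesssim_kM_0$.

Let $Y$ be given by Lemma \ref{l:Y} on each component of $O'$. If $J\subset O$ and $d(J,\Sc)\ge2$, then $\dist(\cdot,\partial O')\approx\ell(J)$ on $J$. For such $J$ let $X_J$ be the value of $Y^3$ at the centre of $J$. For all other squares let $X_J=b_J$. In every case $b_J\lesssim X_J$.

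Call a free square $J$ \emph{steep} if it has a neighbour $J'$ with $w_J>\sigma^{-1}w_{J'}$.

\begin{lemma}\label{l:sums}
For every $R$ we have $\sum_{d(J,\Sc)\le R}X_J\lesssim_RM$. Moreover, $\sum_{J\text{ steep}}b_J\lesssim M$.
\end{lemma}

\begin{proof}
The squares with $d(J,\Sc)\le1$ are counted in $M$. If $J\subset O$ and $2\le d(J,\Sc)\le R$, a shortest chain from $J$ to $\Sc$ leads to one of the curves. So the part of $\partial O'$ in the squares within distance $R+2$ of $J$ has harmonic measure $\gtrsim_R1$ at the centre of $J$. These parts have bounded overlap, and Lemma \ref{l:Y} ii) gives the first claim.

For the second claim we may now assume $d(J,\Sc)\ge3$. By \eqref{e:small}, $b_J\ge\sigma^{-1/2}b_{J'}$. Use the notation of Section \ref{s:sc} in the component containing $J$. On the preimage of $J$ and its neighbours, $|\Xi'|$ and $1-|w|$ are comparable to constants. By Poincar\'e's inequality, the integral in \eqref{e:dirichlet} over this set is $\gtrsim b_J$. Sum over $J$.
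\end{proof}

\subsection{The weight at a gap}
Here we use that $\Cc_e$ is the class with the smaller budget.

\begin{lemma}\label{l:gaps}
We have $\sum_{e\text{ deep}}b_{I_e}\lesssim\sigma M+M_0$.
\end{lemma}

\begin{proof}
Call a ball $B=B(\xi,u)\in\Bc$ \emph{terminal} if no ball $B'\in\Bc$ of the same radius, with centre within $10Ku$ of $\xi$, has $\lambda(B')>2\lambda(B)$. Suppose that $B$ is terminal and that $Z\cap B(\xi,20Ku)$ lies in a single class $\Cc$. We claim that
\begin{equation}\label{e:terminal}
\lambda(B)\lesssim\sigma^{-a'}\big(p(\Cc)+\eps_1^{-\kappa}b(B)\big)+\sigma^{-C}q(B).
\end{equation}
Here $b(B)$ is the sum of $b_J$ over the marked or steep squares $J\subset B(\xi,20Ku)$ with $\ell(J)\ge\sigma^{a'}u$. The exponents are chosen as follows. Let $n$ bound the number of Whitney squares met by a segment of length at most $4Ku$ on which $u/4\le\delta\le4Ku$. Put
\[
a=n+1,\qquad a'=\frac{a+1}{1-\gamma}+1,\qquad m=a+a'+3 .
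\]
These numbers depend only on $s$ and $c_0$. To prove \eqref{e:terminal} we may assume $\lambda(B)>0$.

\smallskip
\emph{Case 1: $\lambda^*(B)>\sigma^{-a}\lambda(B)$.} Since $B$ is terminal, the part of $B^*$ where $\delta\le u/2$ contributes $\lesssim\lambda(B)$ to $\lambda^*(B)$. So some square $I$ containing a point of $B^*$ with $\delta>u/2$ has $w_I\gtrsim\lambda^*(B)$. From that point move straight towards the nearest point of $E$, until $\delta=u/4$. The last square met has weight $\lesssim\lambda(B)$, again because $B$ is terminal.

Hence at some step the weight drops by a factor greater than $\sigma^{-1}$. At the first such step, the square $J$ being left has $w_J\ge\sigma^nw_I\ge\lambda(B)$. If $J$ is free, it is steep and $w_J\le\eps_1^{-\kappa}b_J$. If not, (G4) applies. Either way \eqref{e:terminal} holds.

\smallskip
\emph{Case 2: $\lambda^*(B)\le\sigma^{-a}\lambda(B)$.} We may assume $D(B)\le\lambda^*(B)$, since otherwise $\lambda(B)\le q(B)$. By Lemma \ref{l:align} i), at least half of $\int_B|F|$ comes from squares with $\ell(J)\ge\sigma^{a'}u$. One of them has $\int_{J\cap B}|F|\gtrsim\lambda(B)\ell(J)^2/u$.

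If $J$ is not free, use $w_J\gtrsim\sigma^{a'}\lambda(B)$ and (G4). If $J$ is free, some $z\in J\cap B$ has $\delta(z)|F(z)|\gtrsim\sigma^{a'}\lambda(B)$. Lemma \ref{l:free} then gives
\[
\sigma^{a'}\lambda(B)\lesssim\sigma^{a'+3}\lambda(B)+\sigma^{-C}q(B),
\]
and the first term on the right can be absorbed. This proves \eqref{e:terminal}.

\smallskip
Now let $e$ be deep. Choose $B_e\in\Bc$ of radius $\approx\eta_0r$ containing $I_e$. By Lemma \ref{l:free},
\[
b_{I_e}\lesssim(14\eps_2)^\kappa\big(\sigma^m\lambda^*(B_e)+\sigma^{-C}q(B_e)\big).
\]
Choose $B^0\in\Bc$ of radius $u\approx K\eta_0r$ containing $B_e^*$, so that $\lambda^*(B_e)\lesssim\lambda(B^0)$. While $B^i$ is not terminal, pass to a ball $B^{i+1}$ that shows this. We end at a terminal ball $B^i$ with $\lambda(B^0)\le2^{-i}\lambda(B^i)$.

For small $\eta_0$ we have $u\le1$ and $40Ku<r$. All the centres lie in $E\subset Z$, and consecutive ones are less than $r$ apart. By (G2) they all belong to $\Cc_e$, and so does every point of $Z$ within $20Ku$ of them. Thus \eqref{e:terminal} applies to $B^i$ with $\Cc=\Cc_e$.

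By (G3), a given ball is the terminal ball $B^i$ for $O((1+i)^2)$ gaps. By Lemma \ref{l:sums}, $\sum_Bb(B)\lesssim tM$, since each square is counted at $O(t)$ scales. With (G1) and \eqref{e:q} we obtain
\[
\sum_{e\text{ deep}}b_{I_e}\lesssim\sigma^{m-a'}\,t\,(14\eps_2/\eps_1)^\kappa(M_0+M)+(14\eps_2)^\kappa\sigma^{-C}\|\mu\| .
\]
The lemma follows from \eqref{e:small} and the choice of $C_0$.
\end{proof}

\subsection{The cost of the descents}
We compare each descent with a path of the walk. This path may cross the other chains, and it is estimated with the function $Y$ of the domain that has already been cut.

\begin{lemma}\label{l:descent}
There is $\tau>0$ with the following property. For each $\eta\in(0,1)$ there is $R$ such that the descent from $y$, towards an endpoint $x$ of a gap of length $r$, satisfies
\[
\sum b_I^*\lesssim\sum_{d(I,I_0)\le R}b_I+\eta^{3\tau}\Theta,\qquad
\Theta=\sum_{\substack{J\subset B(x,r)\\d(J,\Sc)\le6}}\Big(\frac{\ell(J)}r\Big)^{3\tau}X_J .
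\]
Here $I_0$ is the first square of the descent, and the implicit constant does not depend on $\eta$.
\end{lemma}

\begin{proof}
Run the walk from $z_0=y$, until the first time $T$ at which it lies in $Z$ or outside $B(x,r/2)$. For $n<T$ the point $z_n$ lies in a free square $I_n$. By Lemma \ref{l:walk} i), if $\eta_0$ is small, then with probability at least $3/4$ the walk ends in $Z\cap B(x,r)$. By (G2), $I_0,\dots,I_{T-1}$ is then a competitor for the descent.

For $z$ in a free square $I$ define
\[
U(z)=\Big(\frac r{\delta(z)}\Big)^\tau\times\begin{cases}Y(z)&\text{if }d(I,\Sc)\ge3,\\ \sum_{d(I,J)\le2}X_J^{1/3}&\text{if }d(I,\Sc)\le2 .\end{cases}
\]
Then $(r/\delta(z))^\tau(b_I^*)^{1/3}\lesssim U(z)$.

Suppose that $d(I_n,\Sc)\ge4$. By Lemma \ref{l:Y} i), the mean of $Y$ over the next step is at most $(1-c)Y(z_n)$. If $\tau$ is small, the same holds for $U$ with a smaller $c$. If instead $d(I_n,\Sc)\le3$, then $U(z_n)$, and $U(z_{n+1})$ when $n+1<T$, are $\lesssim(r/\ell(I_n))^\tau\sum_{d(J,I_n)\le3}X_J^{1/3}$. Since $I_0\in\Sc$, summing over $n$ gives
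\[
\mathbb E\sum_{n<T}U(z_n)\lesssim\sum_JN_J\Big(\frac r{\ell(J)}\Big)^\tau X_J^{1/3}
\le\Big(\sum_JN_J^{3/2}\Big(\frac r{\ell(J)}\Big)^{3\tau}\Big)^{2/3}\Theta^{1/3}.
\]
Here $J$ runs over the squares in $\Theta$, and $N_J$ is the expected number of $n<T$ with $d(I_n,J)\le3$. By Lemma \ref{l:walk}, $N_J\lesssim(\ell(J)/r)^\alpha$, and the sum of $N_J$ over the squares of any one size is $\lesssim1$. So the bracket is $\lesssim1$ when $\tau\le\alpha/12$.

Therefore $\sum_{n<T}U(z_n)\lesssim\Theta^{1/3}$ with probability at least $3/4$. On that event,
\[
\sum_{n<T,\ \delta(z_n)\le\eta r}b_{I_n}^*\le\Big(\sum_{n<T,\ \delta(z_n)\le\eta r}(b^*_{I_n})^{1/3}\Big)^3\lesssim\eta^{3\tau}\Theta .
\]

Finally, take $\eta'\ll\eta$. By Lemma \ref{l:walk} ii), the walk is very likely to stop or to reach $\delta\le\eta'r$ within a number of steps depending only on $\eta'$. By Lemma \ref{l:walk} i), it is then unlikely to return to $\delta>\eta r$. So, for suitable $R$, with probability at least $3/4$ every $n<T$ with $\delta(z_n)>\eta r$ satisfies $n<R$.

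The three events have a common point. Removing repetitions from that path gives the required competitor.
\end{proof}

\begin{proposition}\label{p:M}
We have $M\lesssim_kM_0$.
\end{proposition}

\begin{proof}
Let $\mathcal G\subset\Sc$ consist of the marked squares and the squares $I_e$. For every gap, the squares along its two segments are within bounded distance of $\mathcal G$. By (G3) and Lemma \ref{l:sums}, the sum of $\Theta$ over all the descents is $\lesssim M$. Fix $\eta$ in Lemma \ref{l:descent} so small that, for some fixed $R$,
\[
\sum_{I\in\Sc}b_I^*\le C\sum_{d(I,\mathcal G)\le R}b_I+\tfrac14M .
\]
Apply Lemma \ref{l:prop} along chains of length at most $R$ that start in $\mathcal G$, choosing its parameter smaller at each earlier step. For every $\eta'>0$ this gives
\[
\sum_{d(I,\mathcal G)\le R}b_I\le C_{\eta'}\Big(P+\sum_{e\text{ deep}}b_{I_e}\Big)+\eta'\sum_{d(I,\Sc)\le R'}b_I ,
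\]
where $R'$ does not depend on $\eta'$. The last sum is $\lesssim M$ by Lemma \ref{l:sums}. Since $M$ is finite, a small $\eta'$ gives $M\lesssim P+\sum b_{I_e}$. By \eqref{e:P} and Lemma \ref{l:gaps}, $M\lesssim_kM_0+\sigma M$. The last term is absorbed when $t_0(k)$ is large.
\end{proof}

\section{Proof of Theorem \ref{t:approx}}\label{s:approx}

\begin{proof}[Proof of Proposition \ref{p:main}]
Let $V'$ be a component of $O'$, lying in a cell with label $c$. If $\psi=\max(|f-c|,\eps_1)^\kappa$ on $V'$, put $h=(f-c)/\eps$. Otherwise put $h=(f-f(z_0))/\eps$ for some $z_0\in V'$. In both cases $|h|\le14e^L$.

Transfer Lemma \ref{l:disc} to $V'$. It divides $V'$ into pieces on which $f$ has oscillation at most $\eps/10$. By \eqref{e:carleson}, the integral of $\beta(1+|h|)^{-4}$ over the boundaries of all the pieces, in all the components, is $\lesssim LM$.

Define $\varphi$ as follows.
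\begin{itemize}
\item On the near set outside $O$, and on each piece that contains a point with $|f-c|\le\eps/2$, let $\varphi=c$.
\item On every other piece, let $\varphi$ be a value that $f$ takes there.
\item Outside $\Omega_0$, let $\varphi=f$.
\end{itemize}
Then $|\varphi-f|\le3\eps/5$, so the jumps of $\varphi$ are at most $2\eps$. They occur only on the edges, on $\partial\Omega_0$, and on the boundaries of pieces of the second kind. On the latter $|f-c|\ge\eps/2$, and so $\psi\gtrsim_k\eps^\kappa(1+|h|)^4$ in both cases of the definition of $\psi$. By \eqref{e:outside}, \eqref{e:edges} and Proposition \ref{p:M},
\[
\frac1\eps\int|F|\,d|\nabla\varphi|\lesssim_kL\eps^{-\kappa}M+\sigma^{-C}\|\mu\|\lesssim_kL\eps^{-\kappa}M_0 .
\]
The function $\varphi-f$ has bounded variation and compact support in $\Omega$. Mollifying it gives a smooth competitor for $\Ac(\eps)$ with the same bound.
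\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Fix $k=\max(4,C_0+1)$ and a large $t_0\ge t_0(k)$. For $t\ge0$ put
\[
a(t)=\Ac(e^{t_0-t}),\qquad\omega(t)=kt+t^{3/4},\qquad S=\sup_{t\ge0}e^{-\omega(t)}a(t).
\]
The choice $\varphi=0$ shows that $a(t)=0$ for $t\le t_0$. The choice $\varphi=f$ shows that $a(t)=O(e^t)$, with a constant depending on $F$. So $S<\infty$, and we may assume that $S>0$.

Choose $t>t_0$ with $e^{-\omega(t)}a(t)\ge S/2$. Put $\eps=e^{t_0-t}$, $L=t^{7/8}$ and $\kappa=\omega'(t)\in[k,k+1]$. Since $\omega''(t)=-\frac3{16}t^{-5/4}$,
\[
\omega(t\pm L)\le\omega(t)\pm\kappa L-c\sqrt t .
\]
Hence $a(t\pm L)\le2a(t)e^{\pm\kappa L-c\sqrt t}$. In the notation of Proposition \ref{p:main}, this says that
\[
\eps_1^\kappa\Ac(\eps_1)+\eps_2^\kappa\Ac(\eps_2)\le4e^{-c\sqrt t}\eps^\kappa\Ac(\eps).
\]
That proposition now gives
\[
a(t)\lesssim_kLe^{-c\sqrt t}a(t)+Le^{\kappa L+C_0t}\|\mu\| .
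\]
For $t_0$ large the first term is absorbed, and $a(t)\lesssim e^{kt}\|\mu\|$. Thus $S\lesssim\|\mu\|$. It follows that $\Ac(\eps)\lesssim\eps^{-k-1}\|\mu\|$ for all $\eps\in(0,1)$, which is the theorem.
\end{proof}

\section{Proofs of Theorem \ref{t:corona} and Corollary \ref{c:ex}}\label{s:corona}

\begin{proof}[Proof of Theorem \ref{t:corona}]
Write $a\cdot b=\sum a_jb_j$. Fix a small $\rho$ and put $\Sigma=\{\delta=\rho\}$. Let $m=(m_1,\dots,m_n)$ and $\nu$ be measures on $\Sigma$ such that each component of $\alpha=m+f\nu$ annihilates the holomorphic functions on $\Omega$. We claim that
\begin{equation}\label{e:dual}
|\nu(\Sigma)|\le C'\|m\|,\qquad C'=C\eta^{-k-3}.
\end{equation}

Let $F_j(z)=\pi^{-1}\int(z-\zeta)^{-1}d\alpha_j(\zeta)$. Testing $\alpha_j$ against $1$, and against powers of $(\zeta-x)^{-1}$ with $x\in E$, shows that $F_j=O(|z|^{-2})$ and that $F_j$ vanishes on $\{\delta<\rho\}$. Let $F$ be the matrix with entries $F_{ij}=f_jF_i-f_iF_j$. Then
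\[
\db F_{ij}=f_j\alpha_i-f_i\alpha_j=f_jm_i-f_im_j ,
\]
so $\db F$ has mass $\lesssim\|m\|$.

Mollifications of $F$ by radial kernels of radius at most $\rho/2$ are admissible, and they agree with $F$ on $\{\delta>2\rho\}$. In the limit, \eqref{e:crude} holds for $F$ itself. Apply Theorem \ref{t:approx} to one such mollification and to each $f_j$. Patch the result with $f$ by a cutoff on $\{3\rho\le\delta\le4\rho\}$. Using \eqref{e:crude} on $\{\delta\le4\rho\}$, we obtain a smooth $\varphi$ with
\[
|\varphi-f|\le\eta/2,\qquad\int|F||\nabla\varphi|\lesssim\eta^{-k}\|m\| .
\]
Put $a=\overline\varphi/(\overline\varphi\cdot f)$. Then $a\cdot f=1$, $|a|\lesssim\eta^{-1}$ and $|\db a|\lesssim\eta^{-2}|\nabla\varphi|$. Since $\db a\cdot f=0$, we have $\sum_iF_i\,\db a_i=\sum_{i,j}a_jF_{ij}\,\db a_i$. Therefore
\[
\nu(\Sigma)=\int a\cdot d\alpha-\int a\cdot dm=-\int\sum_{i,j}a_jF_{ij}\,\db a_i-\int a\cdot dm ,
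\]
and \eqref{e:dual} follows.

Give $C(\Sigma)^n\times C(\Sigma)$ the norm $\max\big(\|g\|_\infty/(2C'),\,2\|h\|_\infty\big)$. Consider the subspace of pairs $(g,g\cdot f)$ with $g$ holomorphic in $\Omega$. Its annihilator consists of the pairs $(m,\nu)$ considered above. By \eqref{e:dual} and the Hahn--Banach theorem, the distance from $(0,1)$ to this subspace is at most $1/2$.

So there is a holomorphic $g$ with $|g|\le2C'$ and $|1-g\cdot f|\le1/2$ on $\Sigma$. By the maximum principle these bounds hold on $\{\delta\ge\rho\}$. Let $\rho\to0$ and take a normal limit $g$. Then $g/(g\cdot f)$ is the required solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ex}]
Corona data on one component of $\Omega$ can be extended by constants to the others. So it suffices to realize each domain as a component of the complement of a thick set.

For i), take $E=\overline B\setminus U$, where $B$ is a disc containing a neighbourhood of $\overline U$ whose width is $\diam U$.

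For ii), a regular set of dimension greater than one is thick, by the mass distribution principle. A regular set of dimension less than one has zero length, so it is removable for bounded holomorphic functions and there is nothing to prove.

For iii), let $\lambda=\inf\lambda_j$ and choose $s\in(1,2)$ with $4\lambda^s\ge1$. A ball $B(x,r)$ centred on the set contains a square of the construction of side $\approx r$. The natural probability measure on that square gives mass $4^{-j}$ to each of its descendants of generation $j$, whose side is $\gtrsim\lambda^jr$. So it gives mass $\lesssim(u/r)^s$ to every ball of radius $u$, and the set is thick.
\end{proof}

\end{document}
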